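\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\vol}{\operatorname{vol}}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Nilpotent groups, convex bodies, and $L^1$]{Metric differentiation,
convex bodies and maps from nilpotent groups to $L^1$}
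\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cheeger and Kleiner proved that a Lipschitz map from the Heisenberg group to
$L^1$ is metrically differentiable almost everywhere. We prove this for every
Carnot group, and find the optimal rate at which such a map collapses each
direction. This determines, up to constant factors, the $L^1$ distortion of the
ball of radius $n$ in any finitely generated group of polynomial growth, in
terms of an extremal problem for convex bodies in the horizontal space. The
distortion is at least a multiple of $(\log n)^{1/4}$ unless the group is
virtually abelian, and for the Engel group it is of order
$(\log n/\log\log n)^{1/3}$. We also prove an $L^1$ vertical versus horizontal
inequality in arbitrary step, with the best general exponent.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

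This paper concerns the infinitesimal and the large scale behavior of Lipschitz
maps from nilpotent groups to $L^1$. Its starting point is the differentiation
theorem of Cheeger and Kleiner for the Heisenberg group
\cite[Theorem 1.3]{ckmono}. We remove the restriction on the group, and then
prove a quantitative version which is sharp for each group separately.

\subsection*{Lipschitz maps from Carnot groups}
Let $G$ be a Carnot group with Lie algebra $V_1\oplus\dots\oplus V_s$,
horizontal space $V=V_1$, Carnot--Carath\'eodory distance $d$, dilations $\de_r$
and abelianization map $\pi:G\to V$. We write $d(g)=d(e,g)$ and
$B(r)=\{g\mid d(g)\le r\}$.

\begin{theorem}\label{thm-diff}
Let $f:G\to L^1$ be Lipschitz. For almost every $x\in G$ there is a seminorm
$\|\cdot\|_x$ on $V$ such that
$$
\lim_{r\to0}\frac1r\,\|f(x\,\de_ry)-f(x\,\de_rz)\|_{L^1}=\|\pi(y)-\pi(z)\|_x\,,
$$
locally uniformly in $(y,z)\in G\times G$.
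\end{theorem}

\subsection*{The rate of collapse}
In particular, $f$ collapses the cosets of $[G,G]$. To say how fast, let $\B$ be
the Euclidean unit ball of $V$. A {\bf body} is a compact convex subset of $V$
with nonempty interior which is symmetric about $0$. For a body $Q$, a point
$\zeta\in Q$ and a number $N\ge1$, consider the Macbeath region \cite{macbeath}
$$
M(Q,\zeta,N)=\{X\in V\mid N\zeta\pm X\in(N+1)Q\}\,.
$$
Any body $M$ is the unit ball of a norm on $V$, and so defines a
Carnot--Carath\'eodory distance $d_M$ on $G$. Put
\begin{equation}\label{eqn-kappa}
\ka_N(h)=\inf_{Q\subset\B}\ \sup_{\zeta\in Q}\ d_{M(Q,\zeta,N)}(h)\,,\qquad
D_G(N)=\sup_{h\ne e}\frac{d(h)}{\ka_N(h)}\,.
\end{equation}
Unless we say otherwise, the constants implicit in $\lesssim$ and $\asymp$ depend
only on the group and its metric. We write $\avg$ for an average.

\begin{theorem}\label{thm-rate}
Let $h\in G$ with $d(h)=1$, and let $N\ge1$.
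\begin{enumerate}
\item Every $1$-Lipschitz map $f:G\to L^1$ satisfies
$$
\frac1N\int_{e^{-N}}^1\ \avg_{x\in B(1)}\frac{\|f(x\,\de_rh)-f(x)\|_{L^1}}{r}\;
\frac{dr}r\ \lesssim\ \ka_N(h)\,.
$$
\item There is a $1$-Lipschitz map $f:G\to L^1$ with
$\|f(x\,\de_rh)-f(x)\|_{L^1}\gtrsim r\,\ka_N(h)$ for all $x\in B(1)$ and
$r\in[e^{-N},1]$.
\end{enumerate}
\end{theorem}

Let $c_1(X)$ be the infimal distortion of a bi-Lipschitz embedding of a metric
space $X$ in $L^1$. The asymptotic cone of a finitely generated group of
polynomial growth is a Carnot group \cite{gromov,pansu83}.

\begin{theorem}\label{thm-distortion}
Let $\Gamma$ be an infinite finitely generated group of polynomial growth, with
asymptotic cone $G$ and word balls $B_n^\Gamma$. Then
$$
c_1(B_n^\Gamma)\asymp D_G(\log n)\qquad(n\ge3)\,.
$$
\end{theorem}

\begin{corollary}\label{cor-examples}
If $\Gamma$ is not virtually abelian, then
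$$
(\log n)^{1/4}\lesssim c_1(B_n^\Gamma)\lesssim(\log n)^{1/2}\,.
$$
Moreover, $c_1(B_n^\Gamma)$ is comparable to:
\begin{enumerate}
\item $(\log n)^{1/4}$, if $\Gamma$ is free nilpotent of rank $2$ and step $s\ge2$;
\item $(\log n)^{1/2-1/s}$, if $\Gamma$ is free nilpotent of step $s\ge4$ and rank
at least $s$;
\item $(\log n/\log\log n)^{1/3}$, if $\Gamma$ is a lattice in the Engel group.
\end{enumerate}
\end{corollary}

Thus infinitely many exponents occur, and the distortion need not be comparable
to a power of $\log n$. We do not have a closed expression for $D_G$ in general.

The same method gives an inequality involving all scales at once. Let $\nabla$
denote the horizontal gradient, and let $\Delta_hf(x)=f(xh)-f(x)$.

\begin{theorem}\label{thm-vvh}
Let $2\le j\le s$ and $h\in\exp(V_2\oplus\dots\oplus V_j)$. Then every
$f\in C_c^\infty(G)$ satisfies
$$
\left(\int_0^\infty\left(\frac{\|\Delta_{\de_rh}f\|_1}{r}\right)^{2j}
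\frac{dr}r\right)^{1/2j}\lesssim\ d(h)\,\|\nabla f\|_1\,.
$$
If $G$ is free nilpotent, there is an $h\in\exp V_j$ for which $2j$ cannot be
replaced by any $q\in[1,2j)$.
\end{theorem}

\subsection*{Discussion of the proof}
The geometric input is Lemma \ref{lem-rankone}: if a norm on $V$ is close to the
absolute value of a linear functional, then commutators are short for the
associated distance. Now a map to $L^1(\Omega)$ is the $\ell^1$ sum of its
restrictions to the cells of a partition of $\Omega$. If the partition is fine,
then at a given point most of these summands have a differential which is nearly
of rank one. This gives Theorem \ref{thm-diff}.

For Theorems \ref{thm-rate}(1) and \ref{thm-vvh} we argue by duality. We build a
bounded horizontal vector field one scale at a time, so that the pairing of its
$k$th increment with $\nabla f$ captures the oscillation of $f$ at the $k$th
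scale. To keep the field bounded, each increment must lie in a Macbeath region
about the current value. These regions vary slowly from point to point, and we
use them as the local geometry at each stage.

For Theorem \ref{thm-rate}(2) we run a similar construction with the gradient of
a random function in place of the vector field. A fixed point argument provides
a norm which steers this gradient, and makes the two bounds match.

\subsection*{Comparison with earlier work}
The proofs in \cite{ckbv,ckmono} use cut measures, together with the structure
of sets of finite perimeter or the classification of monotone sets. We use none
of these. For a general Carnot group, the closest earlier result is due to
Eriksson-Bique, Gartland, Le Donne, Naples and Nicolussi-Golo \cite{eglnn}. They
showed that some iterated blow-up of a Lipschitz map collapses $[G,G]$, and
deduced that nonabelian Carnot groups do not bi-Lipschitz embed in $L^1$. Their
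theorem gives neither convergence of the blow-ups nor a rate.

For the Heisenberg group the first rate was obtained by Cheeger, Kleiner and Naor
\cite{ckn}. Naor and Young found the sharp inequalities and distortions for the
Heisenberg groups, with exponent $2$ in dimension at least five \cite{ny18} and
exponent $4$ in dimension three \cite{ny22}. In those cases we contribute only
a different proof. The upper bound $(\log n)^{1/2}$ goes back to Assouad
\cite{assouad}. Ryoo \cite{ryoo} treated all groups of polynomial growth for
uniformly convex targets, and left quantitative statements for $L^1$ as
conjectures.

Several ideas are borrowed. The corrugations in Section \ref{sec-construction}
are inspired by the example in \cite{ny22}. Bounded vector fields were built
scale by scale by Uchiyama \cite{uchiyama}, who used almost orthogonal
increments, and by Bourgain and Brezis \cite{bb}. Slowly varying norms come from
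H\"ormander \cite[Section 1.4]{hormander}. Lemma \ref{lem-bellman} is an instance
of the Bellman function method. The first step of Section \ref{sec-diff} is a
form of the horizontal metric differentiation of Kirchheim and Pauls
\cite{kirchheim,pauls}.

\subsection*{Organization of the paper}
After the preliminaries in Section \ref{sec-prelim}, we prove Theorem
\ref{thm-diff} in Section \ref{sec-diff}. Section \ref{sec-inequality} contains
the inequalities of Theorems \ref{thm-rate}(1) and \ref{thm-vvh}, and Section
\ref{sec-construction} the maps of Theorem \ref{thm-rate}(2). Theorem
\ref{thm-distortion} is deduced in Section \ref{sec-groups}. In Section
\ref{sec-examples} we prove Corollary \ref{cor-examples} and the last assertion
of Theorem \ref{thm-vvh}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Norms on the horizontal space}
Let $m=\dim V$. We integrate with respect to Haar measure, which is bi-invariant.
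For a seminorm $A$ on $V$, let
$$
d_A(g)=\inf\Big\{\sum_iA(X_i)\ \Big|\ g=\exp X_1\cdots\exp X_n,\ X_i\in V\Big\}
$$
and $d_A(x,y)=d_A(x^{-1}y)$. The Euclidean norm gives $d$, and the norm with unit
ball $M$ gives $d_M$. Note that $d_{A+A'}\ge d_A+d_{A'}$. Two norms are
{\bf $L$-equivalent} if their ratio lies in $[L^{-1},L]$.

If $A$ is a norm and $Z\in V_j$, let $\|Z\|_A$ be the infimum of
$\sum A(X_1)\cdots A(X_j)$ over all ways of writing $Z$ as a sum of brackets
$[X_1,[X_2,\dots,X_j]]$ of horizontal vectors.

Let $\F$ be the free Carnot group of step $s$ with horizontal space $V$. By John's
theorem, for any norm $A$ there is a $T\in GL(V)$ with
$A(TX)\le|X|\le\sqrt m\,A(TX)$. It extends to a graded epimorphism $q:\F\to G$.
Then $d_A(q(u))\le d(u)$, and a horizontal path of $A$-length $\ell$ lifts to a
path of length at most $\sqrt m\,\ell$.

\begin{lemma}\label{lem-uniform}
The following hold with constants independent of the norm $A$.
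\begin{enumerate}
\item $d_A(\exp\sum_jZ_j)\asymp\max_j\|Z_j\|_A^{1/j}$ for $Z_j\in V_j$.
\item The metric space $(G,d_A)$ is doubling.
\item If $\sigma:G\to[-1,1]$ is Borel and $\phi\in C_c^\infty(\F)$, then
$$
\sigma_\phi(z)=\int_\F\sigma(z\,q(u))\,\phi(u)\,du
$$
is smooth, and $|X\sigma_\phi|\le CA(X)$, $|XY\sigma_\phi|\le CA(X)A(Y)$ for
$X,Y\in V$. Here $C$ depends only on bounds for the support and the $C^2$ norm
of $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\F$ with the Euclidean norm, (1) and (2) follow from homogeneity and
compactness. Up to a factor $\sqrt m$, each side of (1) is the infimum of the
corresponding quantity over a fiber of $q$. Coverings of balls in $\F$ project to
coverings of balls in $G$, which gives (2). For (3), differentiate in $v$ the
identity $\sigma_\phi(z\,q(v))=\int\sigma(z\,q(u))\,\phi(v^{-1}u)\,du$.
\end{proof}

\begin{lemma}\label{lem-rankone}
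Let $A$ be a norm, $\ell$ a linear functional with $|\ell|\le A$, and
$0<\theta\le1$. Put $A'=|\ell|+\theta A$. If
$h\in\exp(V_2\oplus\dots\oplus V_j)$, then
$d_{A'}(h)\lesssim\theta^{1/j}d_A(h)$.
\end{lemma}

\begin{proof}
Let $X_0$ maximize $\ell$ on the unit ball of $A$. Every $X$ in this ball can be
written as $tX_0+X'$ with $|t|\le1$, $\ell(X')=0$ and $A(X')\le2$. Thus
$A'(X_0)\le2$ and $A'(X')\le2\theta$. When a bracket of $i\ge2$ such vectors is
expanded, the term containing only $X_0$ vanishes. Hence
$\|Z\|_{A'}\le4^i\theta\|Z\|_A$ on $V_i$, and Lemma \ref{lem-uniform}(1) applies.
\end{proof}

\subsection{Slowly varying norms}
Given a norm $A_x$ on $V$ for each $x\in G$, write $d_x=d_{A_x}$ and
$B_x(r)=\{y\mid d_x(x,y)\le r\}$. The family is {\bf $L$-slow} if $A_y$ is
$L$-equivalent to $A_x$ whenever $y\in B_x(10)$.

\begin{lemma}\label{lem-net}
For every $L$-slow family and every $U\subset G$ there is a locally finite set
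$\{x_i\}\subset U$, called a {\bf net} for $U$, with the following properties.
The constant $C_L$ depends only on $L$ and $G$.
\begin{enumerate}
\item The balls $B_{x_i}(1)$ cover $U$.
\item For each $x\in G$, at most $C_L$ of the balls $B_{x_i}(4)$ meet $B_x(1)$,
and for these $A_{x_i}$ is $L^2$-equivalent to $A_x$.
\item Suppose that $Y_i:(G,d_{x_i})\to(V,A_{x_i})$ is $b$-Lipschitz, bounded by
$b$, and supported in $B_{x_i}(4)$. Then $Y=\sum_iY_i$ satisfies
$$
A_x(Y(x))\le C_Lb\,,\qquad A_x(Y(y)-Y(x))\le C_Lb\,d_x(x,y)
$$
for all $x\in G$ and $y\in B_x(1)$. The same is true with the dual norms on the
target.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a maximal subset of $U$ with $d_{x_i}(x_i,x_j)\ge1/L$ for all $i\ne j$. For
any $y\in U$ there is an $i$ with $d_{x_i}(x_i,y)<1/L$ or $d_y(y,x_i)<1/L$, and in
both cases $y\in B_{x_i}(1)$. If $B_{x_i}(4)$ meets $B_x(1)$, comparison at a
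common point shows that the norms are $L^2$-equivalent. Such points $x_i$ lie in
$B_x(1+4L^2)$ and are $L^{-3}$-separated for $d_x$, so Lemma
\ref{lem-uniform}(2) bounds their number. Local finiteness and (3) follow from
(2), after enlarging $C_L$.
\end{proof}

\subsection{Macbeath regions}
By convexity and symmetry, $Q\subset M(Q,\zeta,N)\subset(N+1)Q$, the region
increases with $N$, and $M(Q,\zeta,2N)\subset2M(Q,\zeta,N)$. Therefore $\ka_N$ is
nonincreasing in $N$, and
\begin{equation}\label{eqn-basic}
\frac{d(h)}{N+1}\le\ka_N(h)\le d(h),\qquad \ka_N\le2\ka_{2N},\qquad
\ka_N(\de_rh)=r\ka_N(h).
\end{equation}
Also $M(Q,t\zeta,N)\supset M(Q,\zeta,N)$ for $|t|\le1$, so in \eqref{eqn-kappa} it
suffices to take $\zeta\in\partial Q$.

\subsection{Maps to $L^1$}
A Lipschitz map $f:G\to L^1$ has separable range, so we may assume that the target
is $L^1([0,1])$. Let $\cP_n$ be the $n$th dyadic partition of $[0,1]$. For a
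dyadic interval $E$, define $f_E:G\to\R$ by $f_E(x)=\int_Ef(x)$. Then
\begin{equation}\label{eqn-partition}
\rho^E(x,y):=\int_E|f(x)-f(y)|
=\lim_{n\to\infty}\sum_{E'\in\cP_n,\ E'\subset E}|f_{E'}(x)-f_{E'}(y)|\,,
\end{equation}
and the sequence is nondecreasing. Every sum $\sum_{E\in\cP_n}\pm f_E$ is
$\Lip(f)$-Lipschitz. Hence, wherever the $f_E$ are differentiable,
\begin{equation}\label{eqn-gradsum}
\sum_{E\in\cP_n}|Xf_E|\le\Lip(f)|X|\,,\qquad
\sum_{E\in\cP_n}|\nabla f_E|\le m\Lip(f)\,.
\end{equation}

\section{The proof of Theorem \ref{thm-diff}}\label{sec-diff}

By Pansu's theorem \cite{pansu89}, for almost every $x$, all dyadic intervals $E$
and all $y\in G$,
\begin{equation}\label{eqn-pansu}
\lim_{r\to0}\ r^{-1}\big(f_E(x\,\de_ry)-f_E(x)\big)=\ip{\nabla f_E(x)}{\pi(y)}\,.
\end{equation}
At such points define seminorms on $V$ by the nondecreasing limits
$$
A_x^E(X)=\lim_{n\to\infty}\sum_{E'\in\cP_n,\ E'\subset E}|Xf_{E'}(x)|
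\ \le\ \Lip(f)|X|\,.
$$
Fix such an $x$ which is also a Lebesgue point of $y\mapsto A^E_y(X)$ for all $E$
and all $X$ in a countable dense subset of $V$, hence for all $X\in V$. We show
that the theorem holds at $x$ with $\|\cdot\|_x=A_x^{[0,1]}$.

Let $r_i\to0$. By the Arzel\`a--Ascoli theorem we may pass to a subsequence along
which $r_i^{-1}\rho^E(x\,\de_{r_i}y,x\,\de_{r_i}z)$ converges locally uniformly to a
pseudo-distance $\rho^E_\infty(y,z)$, for every $E$. It suffices to identify
$\rho_\infty=\rho_\infty^{[0,1]}$. Note that
$\rho_\infty=\sum_{E\in\cP_n}\rho^E_\infty$ for each $n$.

Fix $X\in V$. By \eqref{eqn-partition} and Fubini's theorem, for almost every $y$,
$$
r_i^{-1}\rho^E\big(x\,\de_{r_i}y,\,x\,\de_{r_i}(y\exp X)\big)
\le\int_0^1A^E_{x\,\de_{r_i}(y\exp tX)}(X)\,dt\,.
$$
As a function of $y$, the right side tends to $A^E_x(X)$ in $L^1_{\rm loc}$. By
continuity, $\rho^E_\infty(y,y\exp X)\le A_x^E(X)$ for every $y$. Therefore
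\begin{equation}\label{eqn-blowupbound}
\rho_\infty^E\le d_{A^E_x}\,.
\end{equation}

Next we show that most of the seminorms $A^E_x$ are nearly of rank one. Put
$$
a_E=\lim_{n\to\infty}\sum_{E'\in\cP_n,\ E'\subset E}|\nabla f_{E'}(x)|\,,
\qquad a=a_{[0,1]}\le m\Lip(f)\,,
$$
and choose unit vectors $\nu_E$ with $\ip{\nu_E}{\nabla f_E(x)}=|\nabla f_E(x)|$.
The component of a vector $v$ orthogonal to $\nu_E$ has length at most $|v|$, and
at most $(2|v|(|v|-\ip{\nu_E}v))^{1/2}$. Apply this to the vectors
$\nabla f_{E'}(x)$, whose sum is $\nabla f_E(x)$. The Cauchy--Schwarz inequality
gives
$$
A^E_x(X)\le a_E|\ip{\nu_E}X|+b_E|X|\,,
$$
where $b_E=\min\{a_E,\,(2a_E(a_E-|\nabla f_E(x)|))^{1/2}\}$. A second application
gives
$$
\sum_{E\in\cP_n}b_E\le
\Big(2a\Big(a-\sum_{E\in\cP_n}|\nabla f_E(x)|\Big)\Big)^{1/2}\longrightarrow0
\qquad(n\to\infty)\,.
$$
Let $h\in[G,G]$. By \eqref{eqn-blowupbound}, Lemma \ref{lem-rankone} (with
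$\theta\to0$ if $b_E=0$) and H\"older's inequality,
$$
\rho_\infty(y,yh)\lesssim d(h)\sum_{E\in\cP_n}a_E^{1-1/s}b_E^{1/s}
\le d(h)\,a^{1-1/s}\Big(\sum_{E\in\cP_n}b_E\Big)^{1/s}.
$$
Hence $\rho_\infty(y,yh)=0$.

Finally, write $z=y\exp(X)h$ with $X=\pi(z)-\pi(y)$ and $h\in[G,G]$. Then
$\rho_\infty(y,z)\le\|X\|_x$. On the other hand, \eqref{eqn-partition} and
\eqref{eqn-pansu} give $\rho_\infty(y,z)\ge\sum_{E\in\cP_n}|Xf_E(x)|$ for every
$n$. So $\rho_\infty(y,z)=\|X\|_x$. \qed

\section{Bounded vector fields and oscillation}\label{sec-inequality}

\subsection*{A local estimate}
Up to an error at a smaller scale, the oscillation of $f$ on a ball is detected by
a Lipschitz vector field.

\begin{lemma}\label{lem-local}
For every $\eps\in(0,1]$ there is a constant $b=b(\eps,G)$ with the following
property. Let $A$ be a norm, $x\in G$, $B_r=\{y\mid d_A(x,y)\le r\}$,
$f\in C_c^\infty(G)$ and $d_A(g)\le1$. Then there is a $b$-Lipschitz map
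$Y:(G,d_A)\to(V,A)$, bounded by $b$ and supported in $B_4$, such that
$$
\int_{B_1}|\Delta_gf|\le\int_G\ip{\nabla f}Y
+2\sup_{d_A(u)\le\eps}\int_{B_2}|\Delta_uf|\,.
$$
\end{lemma}

\begin{proof}
Choose a horizontal path $\gamma:[0,1]\to G$ from $e$ to $g$ whose velocity
$\gamma'(t)\in V$ satisfies $A(\gamma')\le2$. Its lift $\tilde\gamma$ under
$q:\F\to G$ lies in the ball of radius $2\sqrt m$. Fix a smooth probability density
$\phi$ on $\F$, depending only on $\eps$, such that $d(v^{-1}uv)\le\eps$ whenever
$u\in\operatorname{spt}\phi$ and $d(v)\le2\sqrt m$.

Let $\sigma$ be the sign of $\Delta_gf$ on $B_1$, and zero elsewhere. In
$$
\int_{B_1}|\Delta_gf|=\int_G\sigma(y)\big(f(yg)-f(y)\big)\,dy\,,
$$
replace $f(y)$ by $f(y\,q(u))$ and $f(yg)$ by $f(y\,q(u)g)$, and average against
$\phi(u)\,du$. Since $y\,q(u)g=yg\cdot g^{-1}q(u)g$, and both $q(u)$ and
$g^{-1}q(u)g$ are within $d_A$-distance $\eps$ of $e$, the error is at most the
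last term in the statement. The new integral is
$$
\int_0^1\!\!\int_\F\!\int_G\sigma(y)\,\phi(u)\,
\ip{\nabla f(y\,q(u)\gamma(t))}{\gamma'(t)}\,dy\,du\,dt=\int_G\ip{\nabla f}Y\,,
$$
where $Y(z)=\int_0^1\sigma_{\phi_t}(z)\,\gamma'(t)\,dt$ and
$\phi_t(w)=\phi(w^{-1}\tilde\gamma(t)^{-1})$. This field is supported in $B_4$, and
Lemma \ref{lem-uniform}(3) gives the required bounds.
\end{proof}

\subsection*{The main inequality}

\begin{proposition}\label{prop-main}
For every $L\ge1$ there are constants $K\ge16$ and $C$, depending only on $L$ and
$G$, with the following property. Let
$\emptyset\ne Q_0\subset\dots\subset Q_{n+1}\subset R\,\B$. For $0\le k\le n$ and
$\zeta\in Q_k$ let $A_{k,\zeta}$ be a norm on $V$. Assume that
$A_{k,\zeta}(\zeta'-\zeta)\le1$ implies:
\begin{enumerate}
\item[(a)] $\zeta'\in Q_{k+1}$;
\item[(b)] for $l\in\{k,k+1\}$, the norm $A_{l,\zeta'}$ is $L$-equivalent to
$A_{k,\zeta}$ whenever it is defined.
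\end{enumerate}
Suppose that $\la_k>0$ and $h_k\in G$ satisfy $K\le\la_k/\la_{k+1}\le K^2$, and
$d_{A_{k,\zeta}}(h_k)\le\la_k$ for all $\zeta\in Q_k$. Then
$$
\sum_{k=0}^n\frac{\|\Delta_{h_k}f\|_1}{\la_k}\le CR\,\|\nabla f\|_1
\qquad\text{for all }f\in C_c^\infty(G)\,.
$$
\end{proposition}

\begin{proof}
Put $K=\max\{20L^2,4C_L\}$ and $\eps=L^{-3}K^{-2}$. Let $b$ be given by Lemma
\ref{lem-local}, and put $c=1/(C_Lb)$.

We construct continuous maps $\zeta_k:G\to Q_k$ for $0\le k\le n$, beginning with
a constant map $\zeta_0$. Each defines a family of norms
$A^k_x=\la_k^{-1}A_{k,\zeta_k(x)}$, with distances $d^k_x$ and balls $B^k_x(r)$.
The induction hypothesis is
\begin{equation}\label{eqn-induction}
A_{k,\zeta_k(x)}\big(\zeta_k(y)-\zeta_k(x)\big)\le\tfrac1{10}\,d^k_x(x,y)
\qquad\text{for }y\in B^k_x(10)\,.
\end{equation}
By (b), it implies that the family $A^k$ is $L$-slow. Choose a net $\{x_i\}$ for
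$G$, and put
$$
O_k=\sum_i\ \max_{d^k_{x_i}(g)\le1}\ \int_{B^k_{x_i}(1)}|\Delta_gf|\,.
$$
Then $\|\Delta_{h_k}f\|_1\le O_k$. By (a), $|X|\le2R\la_kA^k_x(X)$. Integrating
along paths of $A^k_{x_i}$-length at most $2$, we obtain the crude bound
\begin{equation}\label{eqn-crude}
O_k\le4R\la_k\sum_i\int_{B^k_{x_i}(3)}|\nabla f|\le4C_LR\,\la_k\|\nabla f\|_1\,.
\end{equation}

Let $k<n$. Apply Lemma \ref{lem-local} at each $x_i$, with the norm $A^k_{x_i}$ and
a maximizing $g$. Let $Y$ be the sum of the resulting fields, and define
$$
\zeta_{k+1}=\zeta_k+c\,\la_k^{-1}Y\,.
$$
By Lemma \ref{lem-net}(3), $A_{k,\zeta_k(x)}(\zeta_{k+1}(x)-\zeta_k(x))\le1$. So
$\zeta_{k+1}$ takes values in $Q_{k+1}$, and
\begin{equation}\label{eqn-compare}
(K/L)\,A^k_x\le A^{k+1}_x\le LK^2A^k_x\,.
\end{equation}
If $y\in B^{k+1}_x(10)$, then $y\in B^k_x(1)$, so \eqref{eqn-induction} and Lemma
\ref{lem-net}(3) give
$$
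A_{k+1,\zeta_{k+1}(x)}\big(\zeta_{k+1}(y)-\zeta_{k+1}(x)\big)
\le2L\,d^k_x(x,y)\le\frac{2L^2}K\,d_x^{k+1}(x,y)\,.
$$
This proves \eqref{eqn-induction} for $k+1$.

We now bound the error terms from Lemma \ref{lem-local}. Cover $B^k_{x_i}(2)$ by
those balls $B^{k+1}_{x'}(1)$ of the next net which meet it. By
\eqref{eqn-compare}, $B^{k+1}_{x'}(1)\subset B^k_{x'}(1)$. So by Lemma
\ref{lem-net}(2), each $x'$ is used for at most $C_L$ indices $i$, and for these
$d^{k+1}_{x'}\le L^3K^2d^k_{x_i}$. In particular, $d^k_{x_i}(u)\le\eps$ implies
$d^{k+1}_{x'}(u)\le1$. The errors therefore add up to at most $2C_LO_{k+1}$. Since
$K\ge4C_L$, we conclude that
$$
\frac{O_k}{\la_k}\le\frac1c\int_G\ip{\nabla f}{\zeta_{k+1}-\zeta_k}
+\frac12\,\frac{O_{k+1}}{\la_{k+1}}\,.
$$
Sum over $k<n$. The integrals telescope and $|\zeta_n-\zeta_0|\le2R$, so
$$
\frac12\sum_{k=0}^n\frac{O_k}{\la_k}\le\frac{2R}c\,\|\nabla f\|_1+\frac{O_n}{\la_n}\,.
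$$
Together with \eqref{eqn-crude}, this proves the proposition.
\end{proof}

\begin{remark}\label{rem-vector}
Mollification on the left commutes with $\nabla$, so the proposition extends to
real Lipschitz functions of compact support. If $f:G\to L^1$ is Lipschitz with
compact support, we may apply it to the functions $f_E$, sum over $E\in\cP_l$,
and let $l\to\infty$. By \eqref{eqn-partition} and \eqref{eqn-gradsum}, it then
holds for $f$, with $\|\nabla f\|_1$ replaced by
$m\Lip(f)\vol(\operatorname{spt}f)$. By Minkowski's inequality, the same extension
applies to an inequality as in Theorem \ref{thm-vvh} with any exponent $q\ge1$.
\end{remark}

\subsection*{The proof of Theorem \ref{thm-rate}(1)}
We may assume that $N$ is an integer. Choose a body $Q\subset\B$ for which the
supremum over $\zeta$ in \eqref{eqn-kappa} is at most $2\ka_N(h)$. Put $n=N$ and
$Q_k=(N+k)Q$. For $\zeta\in Q_k$ let
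$$
M_{k,\zeta}=\{X\mid\zeta\pm X\in Q_{k+1}\}\ \supset\
M\big(Q,\tfrac{\zeta}{N+k},N\big)\,,
$$
and let $A_{k,\zeta}$ be the norm with unit ball $\frac12M_{k,\zeta}$.

Condition (a) is clear. For (b), let $\zeta'=\zeta+v$ with
$v\in\frac12M_{k,\zeta}$. By convexity $\frac12M_{k,\zeta}\subset M_{l,\zeta'}$.
Conversely, let $X\in M_{l,\zeta'}$. The average of the three points
$$
\zeta+v\pm X\in Q_{k+2}\,,\qquad\zeta-v\in Q_{k+1}\,,\qquad\zeta\in Q_k
$$
is $\zeta\pm X/3$, and it lies in $Q_{k+1}$. So $M_{l,\zeta'}\subset3M_{k,\zeta}$,
and (b) holds with $L=3$.

Multiply $f-f(e)$ by a Lipschitz cutoff which is $1$ on $B(2)$ and $0$ off $B(3)$.
Apply Proposition \ref{prop-main} and Remark \ref{rem-vector} with
$r_k=tK^{-k}$, $h_k=\de_{r_k}h$, $\la_k=4r_k\ka_N(h)$ and $R=2N+1$. For $t\le1$ we
get
$$
\sum_{k=0}^N\frac1{r_k}\int_{B(1)}\|f(x\,\de_{r_k}h)-f(x)\|_{L^1}\,dx
\lesssim N\ka_N(h)\,.
$$
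Now integrate over $t\in[1/K,1]$ with respect to $dt/t$. \qed

\subsection*{The proof of the inequality in Theorem \ref{thm-vvh}}
Let $a_0,\dots,a_n\ge0$ satisfy $\sum a_k^2=1$, and put
$\theta_k=\frac16\sum_i2^{-|i-k|}a_i$. Then $\theta_k\ge a_k/6$,
$\frac12\le\theta_{k+1}/\theta_k\le2$ and $\sum\theta_k^2\le\frac14$. Define
$$
Q_k=\Big\{\zeta\ \Big|\ |\zeta|^2\le3\sum_{0\le i<k}\theta_i^2\Big\}\subset\B\,,\qquad
A_{k,\zeta}(X)=\frac{|\ip\zeta X|+\theta_k|X|}{\theta_k^2}\,.
$$
If $A_{k,\zeta}(v)\le1$, then $|\ip\zeta v|\le\theta_k^2$ and $|v|\le\theta_k$. Hence
$|\zeta+v|^2\le|\zeta|^2+3\theta_k^2$, which is (a). The bound on $|v|$ also gives
(b) with $L=16$.

Let $r_k=t(4K)^{-k}$ and $h_k=\de_{r_k}h$. By Lemma \ref{lem-rankone} we may take
$\la_k=C\theta_k^{1/j-2}r_k\,d(h)$, and then $K\le\la_k/\la_{k+1}\le16K$.
Proposition \ref{prop-main} gives
$$
\sum_{k=0}^na_k^{2-1/j}\,\frac{\|\Delta_{h_k}f\|_1}{r_k}\lesssim d(h)\|\nabla f\|_1\,.
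$$
Here $(a_k^{2-1/j})$ is an arbitrary nonnegative unit vector in $\ell^{2j/(2j-1)}$.
By duality, the $\ell^{2j}$ norm of $(\|\Delta_{h_k}f\|_1/r_k)$ obeys the same
bound. As $n$ and $t$ are arbitrary, $k$ may range over all integers. Integrate
the $2j$th power over $t\in[1,4K]$ with respect to $dt/t$. \qed

\section{Maps which collapse slowly}\label{sec-construction}

Throughout this section we fix $N\ge8$ and $h\in G$ with $d(h)=1$, and write
$\eps=1/N$ and $\ka=\ka_N(h)$. In view of \eqref{eqn-basic}, Theorem
\ref{thm-rate}(2) follows from:

\begin{proposition}\label{prop-construction}
There is a function $p:G\to[0,\infty)$, which is an average of functions $d_A$
over norms $A$, with $p\lesssim d$ and $p(h)\gtrsim\ka$, and a map $F:G\to L^1$
with $\Lip(F)\lesssim1$, such that
$$
\|F(y)-F(z)\|_{L^1}\gtrsim p(y^{-1}z)
\qquad\text{if }y,z\in B(2)\text{ and }d(y,z)\ge e^{-N}.
$$
\end{proposition}

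\subsection*{Sections of a norm}
Let $\mathcal N$ be the set of norms $\Phi$ on $V$ with
$\frac12|\cdot|\le\Phi\le|\cdot|$. For $\Phi\in\mathcal N$ and $\xi\ne0$, let
$$
S(\xi)=\{v\mid\Phi(\xi+v)+\Phi(\xi-v)\le2\Phi(\xi)+\eps|\xi|\}\,.
$$
This is a body, and
\begin{equation}\label{eqn-sectionsize}
\tfrac12\eps|\xi|\,\B\subset S(\xi)\subset3|\xi|\,\B\,.
\end{equation}
Let $|\cdot|_\xi$ be the norm with unit ball $S(\xi)$, and let $A_\xi$ be its dual
norm.

\begin{lemma}\label{lem-sections}
If $|\xi'-\xi|_\xi\le1/48$, then $\xi'\ne0$ and $|\cdot|_{\xi'}$ is $8$-equivalent
to $|\cdot|_\xi$.
\end{lemma}

\begin{proof}
Subtract from $\Phi$ a supporting linear functional at $\xi$. The result is a
convex function $\Psi\ge0$ with the same second differences as $\Phi$, and
$\Psi\le\eps|\xi|$ on $\xi+S(\xi)$. Suppose first that $|\xi'-\xi|_\xi\le1/6$, so
that $|\xi'|\ge|\xi|/2$. For $|v|_\xi\le1/2$ we have
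$$
\Psi(\xi'+v)+\Psi(\xi'-v)-2\Psi(\xi')\le2\eps|\xi|\le4\eps|\xi'|\,,
$$
so $v/4\in S(\xi')$ by convexity. Thus $|\cdot|_{\xi'}\le8|\cdot|_\xi$. Under the
hypothesis of the lemma this gives $|\xi-\xi'|_{\xi'}\le1/6$, and we may exchange
$\xi$ and $\xi'$.
\end{proof}

The definition of $\ka$ only provides one point of each body at which $h$ is long.
The next lemma turns this into a statement about many sections of one norm.

\begin{lemma}\label{lem-bellman}
There are $\Phi\in\mathcal N$ and a unit vector $\xi_0$ with $\Phi(\xi_0)\le5/8$,
such that
$$
d_{A_\xi}(h)\gtrsim\ka\,\big(|\xi|-\Phi(\xi)\big)\qquad\text{for all }\xi\ne0\,.
$$
\end{lemma}

\begin{proof}
For a finite list $\eta=(\eta_i)$ of vectors in $V$, put
$$
w(\eta)=\sum_i|\eta_i|\,,\qquad A[\eta]=\sum_i|\ip{\eta_i}{\cdot}|\,,\qquad
J(\eta)=\min\Big\{\frac{10m}{\ka}\,d_{A[\eta]}(h),\ \frac{w(\eta)}2\Big\}.
$$
The function $J$ is even, homogeneous, and superadditive under concatenation of
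lists. It follows that
$$
T\Phi(\xi)=\inf_{\sum\eta_i=\xi}
\Big((1-\eps)\sum_i\Phi(\eta_i)+\eps\,w(\eta)-\eps J(\eta)\Big)
$$
defines an order preserving map $T:\mathcal N\to\mathcal N$. The iterates of the
Euclidean norm decrease to some $\Phi\in\mathcal N$, and $T\Phi=\Phi$ because
infima commute. Put $u=|\cdot|-\Phi\ge0$.

We first find $\xi_0$. Let $Q\subset\B$ be the body with support function $\Phi$.
Choose $\zeta\in\partial Q$ such that $M=M(Q,\zeta,N)$ satisfies $d_M(h)\ge\ka/2$.
The norm with unit ball $M$ is $\sup_{v\in P}|\ip v\cdot|$, where
$$
P=\{v\mid\Phi(v)+N(\Phi(v)-\ip v\zeta)\le1\}\,.
$$
Choose $\eta_1,\dots,\eta_m\in P$ with $|\det(\eta_1,\dots,\eta_m)|$ maximal. By
Cramer's rule, each element of $P$ is a combination of these with coefficients in
$[-1,1]$. Also $|\eta_i|\le2$ and $\Phi(\eta_i)-\ip{\eta_i}\zeta\le\eps$. Since
$\zeta\in\partial Q$, there is an $\eta_0$ with $|\eta_0|=8m$ and
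$\Phi(\eta_0)=\ip{\eta_0}\zeta$.

The list $\eta=(\eta_0,\dots,\eta_m)$ has $d_{A[\eta]}(h)\ge\ka/2$ and
$8m\le w(\eta)\le10m$. So $J(\eta)=w(\eta)/2$. With $\xi=\sum\eta_i$, the equation
$T\Phi=\Phi$ yields
$$
\sum_i\Phi(\eta_i)-m\eps\le\ip\xi\zeta\le\Phi(\xi)
\le\sum_i\Phi(\eta_i)+\eps\sum_iu(\eta_i)-\frac\eps2\,w(\eta)\,.
$$
Thus $\sum u(\eta_i)\ge\frac12w(\eta)-m\ge\frac38w(\eta)$, and one of the vectors
$\eta_i/|\eta_i|$ will serve as $\xi_0$.

For the second assertion we may assume that $|\xi|=1$. Let $0<t<1/2$, and choose a
list $\eta$ which attains the infimum defining $T\Phi(\xi)$ to within $\eps t$. Put
$\omega=\sum\Phi(\eta_i)-\Phi(\xi)\ge0$. Then
$$
(1-\eps)\,\omega+\eps\big(w(\eta)-\Phi(\xi)-J(\eta)\big)\le\eps t\,.
$$
Since $w(\eta)\ge1$ and $J(\eta)\le w(\eta)/2$, this gives both
$J(\eta)\ge u(\xi)-t$ and $\omega\le2\eps$. If $v=\sum t_i\eta_i$ with $|t_i|\le1$,
then $\xi\pm v=\sum(1\pm t_i)\eta_i$, so
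$$
\Phi(\xi+v)+\Phi(\xi-v)\le2\sum_i\Phi(\eta_i)\le2\Phi(\xi)+4\eps\,.
$$
Hence $v/4\in S(\xi)$, which shows that $A[\eta]\le4A_\xi$. Therefore
$40m\,d_{A_\xi}(h)\ge\ka(u(\xi)-t)$, and we let $t\to0$.
\end{proof}

\subsection*{The proof of Proposition \ref{prop-construction}}
Take $\Phi$ and $\xi_0$ from Lemma \ref{lem-bellman}. Let $n=\lfloor N/8\rfloor$,
$K=10^5$ and $\la_k=K^{-k}$. Let $R$ be a large radius, to be chosen below.

We construct random smooth functions $f_0,\dots,f_n$ on $G$, over a finite
probability space, beginning with $f_0(x)=\ip{\xi_0}{\pi(x)}$. Write
$\xi_k=\nabla f_k$. These gradients will not vanish, so they define norms
$A^k_x=\la_k^{-1}A_{\xi_k(x)}$, with distances $d^k_x$ and balls $B^k_x(r)$. The
induction hypothesis is
\begin{equation}\label{eqn-induction2}
|\xi_k(y)-\xi_k(x)|_{\xi_k(x)}\le\tfrac1{480}\,d^k_x(x,y)
\qquad\text{for }y\in B^k_x(10)\,.
\end{equation}
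By Lemma \ref{lem-sections}, the family $A^k$ is then $8$-slow. Choose a net
$\{x_i\}$ for $B(R)$; it is finite. Apply Lemma \ref{lem-uniform}(3) to the
characteristic function of $B^k_{x_i}(3/2)$, with a fixed probability density
supported in the ball of radius $1/2$. This gives a function $\psi_i$ which is $1$
on $B^k_{x_i}(1)$ and $0$ off $B^k_{x_i}(2)$. Put
$$
f_{k+1}=f_k+c\,\la_k\sum_i\pm\,\psi_i\,,
$$
with new independent uniform signs.

The norm dual to $A^k_x$ is $\la_k|\cdot|_{\xi_k(x)}$. So by Lemmas
\ref{lem-uniform}(3) and \ref{lem-net}(3), if $c=c(G)>0$ is small, then
$v=\xi_{k+1}-\xi_k$ satisfies
$$
|v(x)|_{\xi_k(x)}\le\tfrac1{48}\,,\qquad
|v(y)-v(x)|_{\xi_k(x)}\le d^k_x(x,y)\quad\text{for }y\in B^k_x(1)\,.
$$
By Lemma \ref{lem-sections}, $\xi_{k+1}(x)\ne0$ and $A_{\xi_{k+1}(x)}$ is
$8$-equivalent to $A_{\xi_k(x)}$. Hence $B^{k+1}_x(10)\subset B^k_x(1)$, and for $y$
in the smaller ball
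$$
|\xi_{k+1}(y)-\xi_{k+1}(x)|_{\xi_{k+1}(x)}\le16\,d^k_x(x,y)
\le\frac{128}K\,d^{k+1}_x(x,y)\,.
$$
This completes the induction.

Fix $x\in G$. Given the first $k$ stages, $v(x)$ is a symmetric random vector in
$S(\xi_k(x))$. Thus $\E\,\xi_k(x)=\xi_0$, and
$\E\,\Phi(\xi_{k+1}(x))\le(1+\eps)\,\E\,\Phi(\xi_k(x))$. For $k\le n$ it follows that
$$
\E\,\Phi(\xi_k(x))\le\tfrac58\,e^{1/8}\le\tfrac34\,,\qquad
1\le\E|\xi_k(x)|\le\tfrac32\,.
$$
Define
$$
p(g)=\avg_{x\in B(R)}\ \frac1n\sum_{k=0}^{n-1}\E\,d_{A_{\xi_k(x)}}(g)\,.
$$
Then $p\lesssim d$ by \eqref{eqn-sectionsize}, and $p(h)\gtrsim\ka$ by Lemma
\ref{lem-bellman}.

Now let $x\in B(R)$ and $e^{-N}\le d(g)\le4$, and consider the random scales
$$
r_k=24\la_k/d_{A_{\xi_k(x)}}(g)\qquad(0\le k<n)\,.
$$
We have $K/8\le r_k/r_{k+1}\le8K$. So the intervals $(r_k,2r_k]$ are disjoint, and
by \eqref{eqn-sectionsize} they lie in $I=[e^{-\beta N},e^{\beta N}]$ for an
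absolute constant $\beta$. Fix $r\in I$ and put $y=x\,\de_rg$. The sequence
$W_k=f_k(y)-f_k(x)$ is a martingale. The events $E_k=\{r_k<r\le2r_k\}$ are
disjoint, and $E_k$ is determined by the first $k$ stages. By Jensen's inequality,
$$
2\,\E|W_n|\ge\sum_{k<n}\E\big(\chi_{E_k}(|W_k|+|W_{k+1}|)\big)
\ge\sum_{k<n}\E\big(\chi_{E_k}|W_{k+1}-W_k|\big)\,.
$$
On $E_k$ we have $d^k_x(x,y)>24$. If $x\in B^k_{x_i}(1)$, it follows that
$y\notin B^k_{x_i}(2)$, so $\psi_i(x)=1$ and $\psi_i(y)=0$. Averaging over the sign
of $\psi_i$, we see that on $E_k$ the conditional expectation of $|W_{k+1}-W_k|$ is
at least $c\la_k\ge\frac c{48}\,r\,d_{A_{\xi_k(x)}}(g)$. Integration in $r$ gives
\begin{equation}\label{eqn-separation}
\int_I\frac{\E|f_n(x\,\de_rg)-f_n(x)|}r\,\frac{dr}r
\gtrsim\sum_{k<n}\E\,d_{A_{\xi_k(x)}}(g)\,.
\end{equation}

Take $R=2e^{\beta N}$. Define $F(y)$ to be $r^{-1}(f_n(x\,\de_ry)-f_n(x))$, regarded
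as a function of the signs, of $x\in B(2R)$ and of $r\in I$. Here $dx$ and $dr/r$
are normalized to be probability measures. Since $\E|\nabla f_n|\le3/2$
everywhere, $F$ is $\frac32$-Lipschitz. If $y\in B(2)$ and $r\in I$, then
$B(2R)\,\de_ry\supset B(R)$. So the lower bound follows from
\eqref{eqn-separation} with $g=y^{-1}z$, after the change of variables
$x\mapsto x\,\de_ry$. \qed

\section{Groups of polynomial growth}\label{sec-groups}

\subsection*{All directions at once}

\begin{lemma}\label{lem-alldirections}
For $N\ge8$ there is a map $F:G\to L^1$ with $\Lip(F)\lesssim D_G(N)$, such that
$\|F(y)-F(z)\|_{L^1}\ge d(y,z)$ whenever $y,z\in B(2)$ and $d(y,z)\ge e^{-N}$.
\end{lemma}

\begin{proof}
Write $D=D_G(N)$ and $l=\dim G$. For $d(h)=1$, let $p_h$ and $F_h$ be given by
Proposition \ref{prop-construction}, so that $p_h(h)\gtrsim1/D$. The function $p_h$
is symmetric, subadditive and continuous. By Lemma \ref{lem-uniform}(1), if $Z$ is
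a convex combination of $Z^0,\dots,Z^l$, then
$p_h(\exp Z)\lesssim\sum_ip_h(\exp Z^i)$. By Carath\'eodory's theorem, there is
thus a $c=c(G)>0$ such that $\log h$ is not in the closed convex hull of
$$
U_h=\{Z\mid p_h(\exp Z)\le c/D\}\,.
$$
Choose a linear functional $\omega_h$ with $|\omega_h|\le1$ on $U_h$ and
$\omega_h(\log h)>1$.

These functionals span the dual of the Lie algebra, and they form a bounded set
because $p_h\lesssim d$. Choose $\omega_{h_1},\dots,\omega_{h_l}$ whose determinant
is, in absolute value, at least half the supremum. Every $\omega_g$ is a combination
of them with coefficients in $[-2,2]$. So for $d(g)=1$ there is an $i$ with
$|\omega_{h_i}(\log g)|>1/(2l)$. Then $\log(g^{2l})\notin U_{h_i}$, whence
$p_{h_i}(g)\ge c/(2lD)$. By homogeneity $\sum_ip_{h_i}\gtrsim d/D$, and a multiple of
$F_{h_1}\oplus\dots\oplus F_{h_l}$ has the required properties.
\end{proof}

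\subsection*{The growth of $D_G$}
The next lemma allows us to add up maps which work on different ranges of scales.
Its proof rounds a body using the logarithmic Laplace transform, as in the
construction of the entropic barrier \cite{be}.

\begin{lemma}\label{lem-growth}
If $G$ is nonabelian, then $D_G(\Lambda N)\gtrsim\Lambda^{1/2s}D_G(N)$ for all
$\Lambda,N\ge1$.
\end{lemma}

\begin{proof}
If $X\in V$, then taking $\zeta\in\partial Q$ proportional to $X$ shows that
$\ka_N(\exp X)=|X|$. Hence, by Lemma \ref{lem-uniform}(1),
\begin{equation}\label{eqn-layers}
D_G(N)\asymp\max_{2\le j\le s}\ \sup_{0\ne Z\in V_j}\frac{d(\exp Z)}{\ka_N(\exp Z)}\,.
\end{equation}
It is therefore enough to prove $\ka_{\Lambda N}(h)\lesssim\Lambda^{-1/2s}\ka_N(h)$
for $h\in[G,G]$. By \eqref{eqn-basic} we may assume that $N\ge4m$.

Let $Q\subset\B$ be a body, with norm $\|\cdot\|$ and polar body $Q^\circ$. The
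function
$$
b(z)=\log\avg_{\eta\in Q^\circ}e^{\ip\eta z}
$$
is even and convex, and $0\le b(z)\le\|z\|$. Given $z$, put
$\sigma(\eta)=\|z\|-\ip\eta z\ge0$. Contracting $Q^\circ$ by the factor $\frac12$
towards a point at which $\sigma$ vanishes, we see that
\begin{equation}\label{eqn-tail}
\int_{Q^\circ}e^{-\sigma/2}\le2^m\int_{Q^\circ}e^{-\sigma}\,.
\end{equation}
As $b(z/2)\ge0$, this implies $b(z)\ge\frac12\|z\|-m\log2$. So the body
$Q'=\{\zeta\mid b(N\zeta)\le N/4\}$ satisfies $\frac14Q\subset Q'\subset Q$.

Fix $\zeta\in\partial Q'$ and put $z=N\zeta$. Let $A$ be the norm with unit ball
$M(Q,\zeta/\|\zeta\|,N)$. For $\eta\in Q^\circ$,
$$
|\ip\eta X|\le\Big(N+1-\frac{\ip\eta z}{\|\zeta\|}\Big)A(X)\le(1+4\sigma(\eta))A(X)\,.
$$
Let $\mu$ be the probability measure on $Q^\circ$ with density proportional to
$e^{-\sigma}$, and let $\ell(X)=\int\ip\eta X\,d\mu(\eta)$. By \eqref{eqn-tail},
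$\int e^{\sigma/2}d\mu\le2^m$. Thus $|\ell|\lesssim A$. Using
$e^t\le1+t+t^2e^{|t|}$, we also get
$$
b(z+X)-b(z)=\log\int e^{\ip\eta X}d\mu(\eta)\le\ell(X)+CA(X)^2
\qquad\text{if }A(X)\le\tfrac1{16}\,.
$$
Consequently, if $|\ell(X)|+\Lambda^{-1/2}A(X)$ is less than a small constant, then
$b(z\pm X/\Lambda)\le\frac N4(1+\frac1{\Lambda N})$. Since $b$ is convex and
$b(0)=0$, this implies $X\in M(Q',\zeta,\Lambda N)$. Lemma \ref{lem-rankone} now gives
$d_{M(Q',\zeta,\Lambda N)}(h)\lesssim\Lambda^{-1/2s}d_A(h)$. Take the supremum over
$\zeta$ and the infimum over $Q$.
\end{proof}

\subsection*{The proof of Theorem \ref{thm-distortion}}
A quasi-isometry between finitely generated groups changes $c_1(B^\Gamma_n)$ and
$n$ only by bounded factors, since pairs at bounded distance can be separated by
adding the map $x\mapsto\chi_{\{x\}}\in\ell^1(\Gamma)$. By Gromov's theorem
\cite{gromov} and \eqref{eqn-basic}, we may therefore assume that $\Gamma$ is
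torsion-free nilpotent and that $n$ is large. If $\Gamma$ is abelian, both sides
are comparable to $1$, so suppose that it is not. We use two published results.
\begin{itemize}
\item (Breuillard--Le Donne \cite{bld}.) There are $\alpha\in(0,1)$ and a norm $A$ on
$V$ such that the Gromov--Hausdorff distance between $B_n^\Gamma$ and the ball of
radius $n$ in $(G,d_A)$ is $O(n^{1-\alpha})$.
\item (Lee--Naor \cite{ln}.) A Lipschitz map from a subset of a doubling metric
space to a Banach space extends to the whole space. The Lipschitz constant grows by
a factor depending only on the doubling constant.
\end{itemize}
Together, they allow us to transfer a $\Lambda$-Lipschitz map from either of these
two balls to the other. We define the new map on a maximal
$Cn^{1-\alpha}$-separated set using the Gromov--Hausdorff approximation, and then
extend it. The result has Lipschitz constant $\lesssim\Lambda$, and the values at
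corresponding points differ by $O(\Lambda n^{1-\alpha})$. Put $a=1-\alpha/2$. If
$\Lambda\lesssim\log n$, this error is negligible compared with distances of at
least $n^a$.

For the lower bound, let $f:B_n^\Gamma\to L^1$ be noncontracting and
$\Lambda$-Lipschitz. Since $D_G(N)\le N+1$, we may assume $\Lambda\le1+\log n$.
Transfer $f$, extend it to $G$, and rescale by a small multiple of $n$. We get a map
with Lipschitz constant $\lesssim\Lambda$ which contracts distances of at least
$n^{-\alpha/3}$ in $B(2)$ by at most a constant factor. Theorem \ref{thm-rate}(1)
with $N=\frac\alpha3\log n$ gives $\Lambda\ka_N(h)\gtrsim1$ whenever $d(h)=1$. Thus
$\Lambda\gtrsim D_G(N)\gtrsim D_G(\log n)$.

For the upper bound, let $R\ge R_0$, where $R_0$ is a large constant. Rescale the map
of Lemma \ref{lem-alldirections} with $N=\log R$, and transfer it to $B^\Gamma_{4R}$.
Subtract its value at $e$, and multiply by a $\frac1R$-Lipschitz cutoff which is $1$
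on $B^\Gamma_{2R}$ and $0$ off $B^\Gamma_{3R}$. Then take the $\ell^1$ sum of its left
translates by a maximal $R$-separated subset of $\Gamma$. The supports have bounded
overlap, so we obtain $f_R:\Gamma\to L^1$ with $\Lip(f_R)\lesssim D_G(\log R)$ and
$$
\|f_R(x)-f_R(y)\|_{L^1}\gtrsim d_\Gamma(x,y)\qquad\text{if }R^a\le d_\Gamma(x,y)\le R\,.
$$
Take the $\ell^1$ sum of $x\mapsto\chi_{\{x\}}$ and of the maps $f_R$ for
$R=(2n)^{a^i}\ge R_0$, $i=0,1,\dots$. This map satisfies the last lower bound for all
pairs in $B_n^\Gamma$. By Lemma \ref{lem-growth}, its Lipschitz constant is
$$
\lesssim1+\sum_iD_G(a^i\log2n)\lesssim\sum_{i\ge0}a^{i/2s}D_G(\log2n)
\lesssim D_G(\log n)\,.
$$
This completes the proof. \qed

\section{Examples}\label{sec-examples}

In this section $N$ is large. Upper bounds for $\ka_N$ come from choosing a body.
For lower bounds we touch an arbitrary body from outside by a level set of a
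convex function.

\begin{lemma}\label{lem-touch}
Let $\psi:V\to\R$ be convex, and $2$-Lipschitz on $\B$. For every body $Q\subset\B$
there is a $\zeta\in Q$ such that, with $p=\frac N{N+1}\zeta$,
$$
\psi(p\pm X)\le\psi(p)+2/N\qquad\text{for all }X\in\tfrac1{N+1}M(Q,\zeta,N)\,.
$$
\end{lemma}

\begin{proof}
Let $\zeta$ maximize $\psi$ on $Q$. Then $p\pm X\in Q$ and $|p-\zeta|\le1/N$.
\end{proof}

\subsection*{General bounds}
Expanding $|N\nu\pm X|^2$ for a unit vector $\nu$, we find that
\begin{equation}\label{eqn-inner}
M(\B,\nu,N)\supset\{X\mid|\ip\nu X|+N^{-1/2}|X|\le1\}\,.
\end{equation}
In the other direction, let $|\nu_0|=1$ and $0<t\le\frac12$, and apply Lemma
\ref{lem-touch} to $\psi=\ip{\nu_0}\cdot+t|\cdot|^2$. For every $Q\subset\B$ we obtain
$\zeta\in Q$ and $\nu=\nu_0+2tp$ such that
\begin{equation}\label{eqn-outer}
|\nu-\nu_0|\le2t\,,\qquad
M(Q,\zeta,N)\subset\{X\mid|\ip\nu X|\le4,\ |X|\le3\sqrt{N/t}\}\,.
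\end{equation}
By \eqref{eqn-inner} and Lemma \ref{lem-rankone}, $\ka_N\lesssim N^{-1/4}d$ on
$\exp V_2$. By \eqref{eqn-outer}, $\ka_N\gtrsim N^{-1/2}d$ everywhere. So
$N^{1/4}\lesssim D_G(N)\lesssim N^{1/2}$ if $G$ is nonabelian, which gives the first
assertion of Corollary \ref{cor-examples}.

In a Heisenberg group of dimension at least five, every hyperplane $\nu^\perp$
contains two unit vectors whose bracket has size comparable to $1$. There
\eqref{eqn-inner} gives $D_G(N)\asymp N^{1/2}$, in agreement with \cite{ny18}.

\subsection*{Free nilpotent groups}
Let $G=\F$, and view $V_j$ as a subspace of $V^{\otimes j}$. For $0\ne Z\in V_j$, let
$a(Z)$ be the largest $a$ such that $\ip Z{\eta_1\otimes\dots\otimes\eta_j}\ne0$ for
some unit vectors $\eta_i$, of which $a$ are equal to each other. We claim that, with
constants depending on $Z$,
\begin{equation}\label{eqn-free}
\ka_N(\exp Z)\asymp N^{-(j-a(Z))/2j}\,.
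\end{equation}

For the upper bound, complete a unit vector $\nu$ to an orthonormal basis, and write
$Z$ as a combination of brackets of basis vectors with bounded coefficients. The
terms in which $\nu$ occurs more than $a(Z)$ times sum to zero, and may be
discarded. Now use \eqref{eqn-inner} and Lemma \ref{lem-uniform}(1).

For the lower bound, take a tensor $\eta_1\otimes\dots\otimes\eta_j$ as in the
definition of $a(Z)$, with repeated vector $\nu_0$. Replace $\nu_0$ by the vector
$\nu$ of \eqref{eqn-outer}. If $t$ is small, the pairing of the new tensor with $Z$
stays away from zero. Its pairing with a bracket of $j$ elements of $M(Q,\zeta,N)$
is $O(N^{(j-a(Z))/2})$. By Lemma \ref{lem-uniform}(1), this proves \eqref{eqn-free}.
It also gives the same lower bound throughout a neighborhood of $Z$.

Let $a_j$ be the minimum of $a(Z)$ on $V_j\setminus\{0\}$. By \eqref{eqn-layers} and
the compactness of the unit sphere of $V_j$,
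$$
D_\F(N)\asymp\max_{2\le j\le s}N^{(1-a_j/j)/2}\,.
$$
Always $a_2=1$. If $m=2$, then every word of length $j$ contains some letter at
least $j/2$ times, so $a_j\ge j/2$. This proves Corollary \ref{cor-examples}(1).

Suppose $m\ge s\ge4$. A tensor with $a(Z)=1$ is alternating, whereas brackets of length
at least three vanish in the exterior algebra. So $a_j\ge2$ for $j\ge3$. For linearly
independent $X_1,\dots,X_{s-1},Y$, the element
$$
Z=\sum_{\tau\in S_{s-1}}\operatorname{sgn}(\tau)\,
[X_{\tau(1)},[\dots,[X_{\tau(s-1)},Y]]]
$$
is nonzero, since the word $X_1\cdots X_{s-1}Y$ has coefficient $1$. By
antisymmetry, its expansion in any basis involves only words in which each letter
occurs at most twice. Thus $a_s=2$, which proves Corollary \ref{cor-examples}(2).

Finally, let $X,Y$ be orthonormal. Then $Z=(\operatorname{ad}X)^{j-1}Y$ has
$a(Z)=j-1$. Let $h$ be the dilate of $\exp Z$ with $d(h)=1$, so that
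$\ka_N(h)\asymp N^{-1/2j}$. Suppose that the inequality of Theorem \ref{thm-vvh} holds
for $h$ with an exponent $q\ge1$. By Remark \ref{rem-vector} it applies to a cutoff of
the map in Theorem \ref{thm-rate}(2), and gives $N^{1/q-1/2j}=O(1)$. Hence $q\ge2j$.
This completes the proof of Theorem \ref{thm-vvh}.

\subsection*{The Engel group}
Here $V=\R^2$, and the nonzero brackets of basis vectors are $[e_1,e_2]=Z$ and
$[e_1,Z]=W$. Thus $[X,[X',X'']]=x_1\det(X',X'')\,W$ for $X=(x_1,x_2)$. Let $|M|$ be
the area of a body $M$, and let $w(M)=\max_Mx_1$. By Lemma \ref{lem-uniform}(1),
$$
d_M(\exp Z)\asymp|M|^{-1/2}\,,\qquad d_M(\exp W)\asymp\big(w(M)\,|M|\big)^{-1/3}\,.
$$
From \eqref{eqn-inner} and \eqref{eqn-outer} we get $\ka_N(\exp Z)\asymp N^{-1/4}$. By
\eqref{eqn-layers}, Corollary \ref{cor-examples}(3) follows from:

\begin{lemma}
$\ka_N(\exp W)\asymp(\log N/N)^{1/3}$.
\end{lemma}

\begin{proof}
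Write $M'=\frac1{N+1}M(Q,\zeta,N)$ and $p=\frac N{N+1}\zeta$, so that
$M'=\{X\mid p\pm X\in Q\}$. We must show that
$\sup_Q\inf_\zeta w(M')|M'|\asymp1/(N^2\log N)$.

Given $Q\subset\B$, apply Lemma \ref{lem-touch} to $\psi=x_1+N^{-1}\cosh(ax_2)$, where
$a=\frac12\log N$. Put $H=\cosh(ap_2)$. For $X\in M'$, the second difference of $\psi$
and its tangent plane at $p$ give, respectively,
$$
|x_2|\le\frac2{a\sqrt H}\,,\qquad\Big|x_1+\frac{a\sinh(ap_2)}N\,x_2\Big|\le\frac2N\,.
$$
Hence $w(M')\lesssim\sqrt H/N$ and $|M'|\lesssim1/(Na\sqrt H)$, which is the upper
bound.

For the lower bound, define $a$ instead by $\cosh a=N+1$, and put
$$
\psi=x_1^2+N^{-1}(\cosh(ax_2)-1)\,,\qquad Q=\{\psi\le1\}\subset[-1,1]^2\,.
$$
Rescaling $Q$ to fit in $\B$ affects only the constants. Let $\zeta\in Q$. By
convexity $\psi(p)\le1-\frac1{N+1}$, and $H=\cosh(ap_2)\le N+1$. Let $\ell$ be the
derivative of $\psi$ at $p$. If $c$ is a small absolute constant, then
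$\psi(p+X)\le\psi(p)+\ell(X)+\frac1{4N}$ on the rectangle
$$
P=\Big\{|x_1|\le\frac c{\sqrt N}\,,\ |x_2|\le\frac c{a\sqrt H}\Big\}\,.
$$
So $M'\supset P\cap\{|\ell|\le\frac1{4N}\}$. On $P$ we have $|\ell|\lesssim N^{-1/2}$,
and the lengths of parallel slices of $P$ do not increase away from the origin.
Therefore
$$
|M'|\gtrsim N^{-1/2}|P|\gtrsim\frac1{Na\sqrt H}\,.
$$
Moreover $M'$ contains $(\frac1{8N},0)$. Since $|\ell(e_1)|\le2$ and
$\ell(e_2)=a\sinh(ap_2)/N$, it also contains a point of $P\cap\ker\ell$ with
$x_1=c\,|\sinh(ap_2)|/(2N\sqrt H)$. As $|\sinh(ap_2)|\ge H-1$, we get
$w(M')\gtrsim\sqrt H/N$. Thus $w(M')|M'|\gtrsim1/(N^2a)$ for every $\zeta\in Q$, and
$a\asymp\log N$.
\end{proof}

\end{document}
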